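\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\MET}{\mathsf{MET}}
\newcommand{\EMD}{\mathsf{EMD}}
\newcommand{\capa}{\mathsf{cap}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}

\title{{\bf Coarse differentiation and the 0-extension problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the metric relaxation and the earthmover relaxation of the 0-extension problem with $k$ terminals both have integrality gap $\Omega(\log k/\log\log k)$. This matches the 2003 upper bound of Fakcharoenphol, Harrelson, Rao, and Talwar. Assuming the Unique Games Conjecture, their algorithm is therefore optimal up to a constant factor.

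The earlier lower bounds for the two relaxations were $\Omega((\log k)^{2/3})$ and $\Omega(\sqrt{\log k})$. The proof applies coarse differentiation, in the form used by Lee and Raghavendra for cuts, to maps from a torus into a graph of large girth.
\end{abstract}

\section{Introduction}

Many algorithms for graph partitioning first compute a metric by linear programming and then round it using a random partition. The 0-extension problem, introduced by Karzanov \cite{Kar98}, is a basic test of this method. It generalizes Multiway Cut, and it is a special case of Metric Labeling \cite{KT02}. The rounding procedures designed for it also underlie the Lipschitz extension theorems of \cite{LN05} and the vertex sparsifiers of \cite{Moi09,LM10,EGKRTT14}. In this paper we determine, up to a constant factor, how much such a rounding must lose.

\medskip
\noindent
{\bf 0-extensions and their relaxations.}
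An instance consists of a graph $G=(V,E)$ with capacities $\capa(uv)\ge0$, a set $T\subseteq V$ of $k$ {\em terminals}, and a metric $d$ on $T$. A {\em 0-extension} is a map $\rho:V\to T$ that fixes every terminal. We call $\rho(v)$ the {\em label} of $v$. The cost of $\rho$ is
$$
\sum_{uv\in E}\capa(uv)\,d(\rho(u),\rho(v)),
$$
and $\OPT$ denotes the least possible cost.

There are two standard relaxations. The {\em metric relaxation} minimizes $\sum\capa(uv)\,d'(u,v)$ over all semi-metrics $d'$ on $V$ that agree with $d$ on $T$. We write $\MET$ for its value. The {\em earthmover relaxation} \cite{CKNZ04,AFHKTT04} assigns to each $v\in V$ a probability measure $\mu_v$ on $T$, where each terminal receives its own point mass, and minimizes $\sum\capa(uv)\,W_1(\mu_u,\mu_v)$. Here
$$
W_1(\mu,\mu')=\max\left\{\int f\,d\mu-\int f\,d\mu' \;:\; f:T\to\R \text{ is 1-Lipschitz}\right\}
$$
is the transportation distance. We write $\EMD$ for the value of this relaxation. Then $\MET\le\EMD\le\OPT$, and the {\em integrality gaps} are the suprema of $\OPT/\MET$ and $\OPT/\EMD$ over instances with $k$ terminals.

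C\u{a}linescu, Karloff, and Rabani \cite{CKR04} proved that $\OPT\le O(\log k)\,\MET$. Fakcharoenphol, Harrelson, Rao, and Talwar \cite{FHRT03} improved the factor to $O(\log k/\log\log k)$, by a polynomial-time rounding algorithm. Their work left the following question open.
\begin{quote}
{\em Is $\log k/\log\log k$ the true order of the integrality gap, or can one of the two relaxations be rounded with a smaller loss?}
\end{quote}
For the earthmover relaxation, the answer also bears on algorithms in general. Manokaran, Naor, Raghavendra, and Schwartz \cite{MNRS08} proved that, for every fixed terminal metric and assuming the Unique Games Conjecture, it is NP-hard to approximate 0-extension within any factor smaller than the earthmover gap for that metric.

\medskip
\noindent
{\bf Lower bounds on the integrality gap.}
An example built from expanders gives a gap of $\Omega(\sqrt{\log k})$ for the metric relaxation \cite{CKR04}. Karloff, Khot, Mehta, and Rabani \cite{KKMR09} obtained the same bound for the earthmover relaxation. Schwartz and Tur \cite{ST21} raised the bound for the metric relaxation to $\Omega((\log k)^{2/3})$, using random extensions of graphs and a topological argument. To our knowledge, these are the strongest earlier results.

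We show that there are instances with $k$ terminals for which
$$
\OPT\ \ge\ \Omega\left(\frac{\log k}{\log\log k}\right)\EMD .
$$
Both gaps are therefore $\Theta(\log k/\log\log k)$. Under the Unique Games Conjecture, so is the best approximation ratio achievable in polynomial time.

\subsection{Results and techniques}

Our starting point is the argument of Lee and Raghavendra \cite{LR10} for the flow/cut gap of series-parallel graphs, which rests on the coarse differentiation method of Eskin, Fisher, and Whyte \cite{EFW07}. The length of the image of a path can only grow when the path is sampled more finely. If that length is bounded, then at some scale it barely grows, and at such a scale almost all cuts cross the path at most once. We apply this reasoning to the partition defined by a 0-extension.

\medskip

Our terminals form a periodic graph of girth at least of order $n\log n$, drawn on an $n$-dimensional flat torus $Y$. An edge has length $1$ in the graph but Euclidean length $\sqrt n$. Along a path these displacements largely cancel, so that $n$ steps move a distance of only $O(n)$. There are $k=e^{O(n\log n)}$ terminals. The other vertices of the instance represent diffuse probability measures on the terminals, and $\EMD=O(1)$. We prove that $\OPT=\Omega(n)$ by gaining a factor of $\sqrt n$ twice.

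The first factor comes from the fact that a partition of finite perimeter has only one normal direction at almost every point of its boundary. In Section \ref{sec:flat} we use this to turn 0-extensions of cost $K$ into a map $\rho:Y\to T$ under which a standard Gaussian step, whose length is about $\sqrt n$, moves the label by $O(K)$ on average. This already forces $K=\Omega(\sqrt n)$.

The second factor comes from the divergence theorem. If $\rho(y)$ stays near $y$, then the position of $\rho(y)$, viewed as a vector field, has average divergence about $n$. A boundary between two distant labels contributes at most a constant times its cost to this divergence. A boundary between adjacent labels can contribute $\sqrt n$ times its cost, and we must show that these contributions cancel. The terminal graph is locally a tree, so we can average the position along a path of $n$ steps toward a root. We take the root to be the median of three nearby labels, which varies slowly with $y$. The scale at which these labels should be sampled depends on $y$. Coarse differentiation shows that only polynomially many scales have to be tried, and this is why girth of order $n\log n$ is enough. The argument is carried out in Section \ref{sec:lb}, and the main result is Theorem \ref{thm:main}.

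In Section \ref{sec:sparse} we deduce a tight lower bound for flow sparsifiers built from 0-extensions. We also show that a gap of $\Omega(\sqrt{\log k/\log\log k})$ persists when any number $F(k)$ of additional labels is allowed. Section \ref{sec:flat} uses compactness, so we obtain no explicit bound on the number of non-terminal vertices.

\medskip

Several other ingredients have precedents. Cheeger and Kleiner \cite{CK10} used the local structure of sets of finite perimeter to rule out embeddings into $L_1$. The loss of $\sqrt n$ in partitioning Euclidean space appears in \cite{CCGGP98}. Random extensions of graphs of large girth were brought to the 0-extension problem in \cite{ST21}. Property (ii) of Lemma \ref{lem:graph} is modeled on Grothendieck's theorem that operators from $\ell_1$ to $\ell_2$ are absolutely summing. The use of a root is suggested by Lipschitz extension on trees \cite{Mat90}, and our repeated trials resemble the rounding in \cite{KT02}.

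\section{Preliminaries}

The letters $c$ and $C$ denote positive universal constants, whose values may change from line to line. Throughout, $n$ is a sufficiently large power of $2$, and
$$
L=\lceil 40\,n\ln n\rceil,\qquad R=n^6,\qquad J=n^8 .
$$
Let $Y=\R^n/R\Z^n$ and $\Lambda=\Z^n/R\Z^n$. We use $|\cdot|$ for the Euclidean norm and for the distance it induces on $Y$, and $\lfloor y\rfloor\in\Lambda$ is the coordinatewise floor of $y\in Y$. In expectations, $y$ is uniform on $Y$ and $g$ is an independent standard Gaussian vector in $\R^n$. If $f$ is bounded and measurable, then $y\mapsto\E_g f(y+\sigma g)$ is smooth, and
\begin{equation}\label{eq:gauss}
\nabla_y\,\E_g f(y+\sigma g)=\sigma^{-1}\,\E_g\left[f(y+\sigma g)\,g\right].
\end{equation}

\subsection{Labeled graphs and the terminal metric}

Let $H$ be a graph in which each edge $e$ has an orientation $(e^-,e^+)$ and a vector $b_e\in\{-1,1\}^n$. The {\em displacement} of a path is the sum of the vectors $\pm b_e$ over its edges, where the sign records the direction of traversal.

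\begin{lemma}\label{lem:graph}
There is such a graph $H$, on a vertex set $S$ with $|S|\le e^{CL}$, that has no cycle of length at most $2L$ and satisfies the following.
\begin{enumerate}
\item[(i)] Every path with $r\le n$ edges has displacement of norm at most $C\sqrt{rn}$.
\item[(ii)] For all $\varphi\in\R^S$ and $\xi\in\R^n$,
$$
\frac1{|E(H)|}\sum_{e\in E(H)}\left|\varphi(e^+)-\varphi(e^-)+\langle\xi,b_e\rangle\right|\ \ge\ \frac{|\xi|}{10}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=10^4$. By \cite{ES63}, there is a $\Delta$-regular graph of girth greater than $2L$ on a set $S$ of at most $e^{CL}$ vertices. It has $m=\Delta|S|/2\ge2^L$ edges. Orient them arbitrarily, and choose the vectors $b_e$ independently and uniformly. A signed sum $X$ of $r$ of these vectors satisfies $\E\,e^{|X|^2/(4r)}\le2^{n/2}$, so
\begin{equation}\label{eq:tail}
\Pr\left[|X|^2>4r(n+t)\right]\le e^{-t}.
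\end{equation}
Each of the following three events has probability tending to $1$ as $n\to\infty$.

First, every vector in $\{-1,1\}^n$ occurs on at least $0.9\cdot2^{-n}m$ edges. This follows from Chebyshev's inequality, since $4^n/m\to0$. Khintchine's inequality, with constant $1/\sqrt3$, then gives $\frac1m\sum_e|\langle\xi,b_e\rangle|\ge|\xi|/2$ for every $\xi$.

Second, $|\frac1m\sum_e o_eb_e|\le\frac1{10}$ for every $o\in\{-1,1\}^m$ that describes an acyclic orientation. Two distinct orientations with the same out-degrees differ on a set of edges containing a directed cycle, so there are at most $(\Delta+1)^{|S|}$ acyclic orientations. Apply \eqref{eq:tail} with $t=|S|\ln(\Delta+1)+n$. With probability at least $1-e^{-n}$, all of them satisfy
$$
\Big|\frac1m\sum_e o_eb_e\Big|^2\le\frac{8n}m+\frac{8\ln(\Delta+1)}{\Delta}\le\frac1{100}.
$$

Third, call a path with $r\le n$ edges {\em exceptional} if its displacement has norm greater than $\sqrt{52rn}$. An edge lies on at most $n^2\Delta^n$ paths with at most $n$ edges. By \eqref{eq:tail} with $t=12n$, it lies on an exceptional path with probability at most $e^{-2n}$. The third event is that at most $e^{-n}m$ edges lie on exceptional paths.

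Fix an outcome in all three events, and form $H$ by deleting the edges of exceptional paths. Then (i) holds. Given $\varphi$, order $S$ by the value of $\varphi$ to obtain an acyclic orientation $o$ with $o_e(\varphi(e^+)-\varphi(e^-))\ge0$ for all $e$. Then
$$
\left|\varphi(e^+)-\varphi(e^-)+\langle\xi,b_e\rangle\right|\ \ge\ \tfrac12\left(|\langle\xi,b_e\rangle|+o_e\langle\xi,b_e\rangle\right).
$$
Over the original $m$ edges, the right side has average at least $|\xi|/5$. The deleted edges contribute at most $e^{-n}\sqrt n\,|\xi|$ to that average, and (ii) follows.
\end{proof}

\begin{definition}[The terminal metric]
Let $T=S\times\Lambda$. For $z=(i,p)\in T$, write $p(z)=p$. For all $e\in E(H)$ and $p\in\Lambda$, join $(e^-,p)$ to $(e^+,p+b_e)$ by a {\em short edge} of length $1$. Join every two distinct points $z,z'\in T$ by a {\em long edge} of length $L+\lceil|p(z)-p(z')|\rceil$. Let $d$ be the resulting shortest-path metric.
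\end{definition}

The metric $d$ takes integer values, and $|T|\le e^{Cn\ln n}$. The short edges form a covering graph of $H$, so they contain no cycle of length at most $2L$. This has two consequences.

\begin{observation}\label{obs:tree}
In any open ball of radius $L/2$ in $T$, the short edges form a tree. Any two points of the ball are joined by a unique shortest path in $T$, namely their path in this tree.
\end{observation}

\begin{observation}\label{obs:holder}
For all $z,z'\in T$, we have $|p(z)-p(z')|\le C\big(d(z,z')+\sqrt{n\,d(z,z')}\big)$.
\end{observation}

For $d(z,z')\le n$, the second observation is Lemma \ref{lem:graph}(i). Otherwise, a shortest path from $z$ to $z'$ has at most $d(z,z')/L$ long edges. Its short edges therefore split into $O(d(z,z')/n)$ subpaths with at most $n$ edges each, and each subpath has displacement $O(n)$.

We fix a vertex $i_0\in S$ and define $\tau:Y\to T$ by $\tau(y)=(i_0,\lfloor y\rfloor)$.

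\subsection{The instances and their earthmover solutions}

Let $q=|S|$ and $\Omega=[0,1/q)^S\times Y$. We write points of $\Omega$ as $x=(a,y)$. For $e\in E(H)$, put
$$
v_e=(\1_{e^+}-\1_{e^-},\,b_e)\in\Z^S\times\Z^n .
$$

\begin{definition}[The instance $I_N$]
For an integer $N\ge1$, let $\delta=1/(qN)$, and let $X\subseteq\Omega$ be the set of points whose coordinates are multiples of $\delta$. The instance $I_N$ has vertex set $X\sqcup T$ and terminal metric $(T,d)$. It has the following edges at each $x=(a,y)\in X$, whenever the other endpoint exists:
\begin{itemize}
\item an edge to $x+\delta v_e$, of capacity $\big(\delta\,|E(H)|\,|X|\big)^{-1}$, for each $e\in E(H)$;
\item an edge to $x+\delta v$, of capacity $\big(\delta L(q+n)|X|\big)^{-1}$, for each of the $q+n$ coordinate vectors $v$;
\item an edge to $\tau(y)$, of capacity $\big(n^4|X|\big)^{-1}$.
\end{itemize}
\end{definition}

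\begin{lemma}\label{lem:emd}
For every $N$, we have $\EMD(I_N)\le5$.
\end{lemma}

\begin{proof}
Let $B=n^3$. For $a\in[0,1/q)^S$, consider the probability vector $m(a)=a+(1-\sum_ia_i)\1_{i_0}$. For $x=(a,y)\in\Omega$, let $\mu_x$ be the law of $(i,\lfloor y+Bg\rfloor)$, where $i$ has law $m(a)$ and is independent of $g$.

Fix a 1-Lipschitz function $f:T\to\R$, and let $F_i(y)=\E_g f(i,\lfloor y+Bg\rfloor)$. Then $\int f\,d\mu_x=\sum_im_i(a)F_i(y)$. The random variable $f(i,\lfloor y+Bg\rfloor)-f(i,\lfloor y\rfloor)$ has $L_2$ norm at most $2B\sqrt n$, and $|f(i,p)-f(j,p)|\le L$ for all $i,j,p$. Differentiating the Gaussian density once and twice shows that, for every $b\in\R^n$,
\begin{equation}\label{eq:F}
|\partial_bF_i|\le2\sqrt n\,|b|,\qquad
|\partial_b^2F_i|\le\frac{3\sqrt n\,|b|^2}{B},\qquad
|\partial_b(F_i-F_j)|\le\frac{L|b|}{B}.
\end{equation}
For $b=b_e$, the last two bounds are at most $1$. The derivative of $\int f\,d\mu_x$ in the direction $v_e$ is
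$$
F_{e^+}(y)-F_{e^-}(y)+\sum_im_i(a)\,\partial_{b_e}F_i(y).
$$
By \eqref{eq:F} and Taylor's formula, this is within $2$ of $F_{e^+}(y+b_e)-F_{e^-}(y)$. Because of the short edges, the latter quantity has absolute value at most $1$. Hence $W_1(\mu_x,\mu_{x+\delta v_e})\le3\delta$.

The derivative of $\int f\,d\mu_x$ in any coordinate direction is at most $L$ in absolute value. Finally, the average distance from $\tau(y)$ to a sample of $\mu_x$ is at most $2B\sqrt n\le n^4$. So the three kinds of edges cost at most $3$, $1$, and $1$.
\end{proof}

\section{Coarse differentiation}\label{sec:diff}

This section studies maps on $Y$ that move little under Gaussian steps. We first establish two regularity properties of such maps, and then show that cheap 0-extensions produce them.

\begin{definition}
A measurable map $\rho$ from $Y$ to a finite metric space has {\em rate at most $K$} if
$$
\E_{y,g}\,d\big(\rho(y+\sigma g),\rho(y)\big)\le K\sigma\qquad\text{for every }\sigma\in2^{\Z}.
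$$
\end{definition}

The next lemma is the coarse differentiation argument of \cite{EFW07,LR10}, applied to the partition of $Y$ by labels.

\begin{lemma}[Coarse differentiation]\label{lem:diff}
Suppose that $\rho:Y\to T$ has rate at most $K$. Then there is a scale $s\in\{n2^{-1},\dots,n2^{-J}\}$ for which the set
$$
Z=\left\{y\in Y:\ \Pr_g[\rho(y+sg)=z]<\tfrac13\ \text{ for every }z\in T\right\}
$$
satisfies $\Pr[y\in Z]\le6Ks/J$.
\end{lemma}

\begin{proof}
Let $\alpha(\sigma)=\sigma^{-1}\Pr[\rho(y+\sigma g)\ne\rho(y)]$. Distinct terminals are at distance at least $1$, so $0\le\alpha(\sigma)\le K$ for $\sigma\in2^\Z$. Let $\beta(\sigma)$ be the probability that $\rho(y)$ differs from both $\rho(y-\sigma g)$ and $\rho(y+\sigma g)$. Any three labels satisfy
$$
\1[z_1\ne z_2]+\1[z_2\ne z_3]\ \ge\ \1[z_1\ne z_3]+\1[z_1\ne z_2\text{ and }z_2\ne z_3].
$$
Averaging this over the triples $y-\sigma g,\ y,\ y+\sigma g$ gives
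$$
\alpha(\sigma)-\alpha(2\sigma)\ge\frac{\beta(\sigma)}{2\sigma}.
$$
The left sides telescope over the $J$ scales, so one scale $s$ satisfies $\beta(s)\le2Ks/J$. For each fixed $y\in Z$, the event defining $\beta(s)$ has probability at least $\frac13$. Hence $\Pr[y\in Z]\le3\beta(s)$.
\end{proof}

\subsection{Differentiation for families of lines}

Fix $s\in2^\Z$. Call a scale $\sigma\in\{s,2s,4s,\dots\}$ {\em bad at $y$} if
$$
\Pr_g\big[d(\rho(y+\sigma g),\rho(y))\le n\big]<\tfrac14 .
$$
Let $\kappa(y)$ be the reciprocal of the smallest scale that is bad at $y$, with $\kappa(y)=0$ if there is none. Estimating $\kappa$ one scale at a time would lose a factor equal to the number of scales. Working along lines avoids this loss.

\begin{lemma}\label{lem:lines}
If $\rho:Y\to T$ has rate at most $K$, then $\E\,\kappa(y)\le4K/n$.
\end{lemma}

\begin{proof}
Let $M(y,g)$ be the reciprocal of the smallest $\sigma\in\{s,2s,4s,\dots\}$ for which both labels $\rho(y\pm\sigma g)$ are at distance greater than $n$ from $\rho(y)$. Set $M(y,g)=0$ if there is no such $\sigma$. A scale that is bad at $y$ has this property with probability at least $\frac12$, so $\kappa(y)\le2\,\E_gM(y,g)$.

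Fix $y$ and $g$, and put $z_j=\rho(y+jsg)$ for $j\in\Z$. Define $h:\Z\to\R$ by $h(0)=0$ and $h(j+1)-h(j)=d(z_j,z_{j+1})$. The level sets of $\lfloor h/n\rfloor$ divide $\Z$ into intervals, and labels in the same interval are at distance less than $n$.

Suppose that $j$ lies in the interval $I$, and that $z_{j-l}$ and $z_{j+l}$ are both at distance greater than $n$ from $z_j$. Then $|I|<2l$. It follows that $M(y+jsg,g)\le2/(|I|s)$ for all $j\in I$, so these values sum to at most $2/s$ over $I$. At most $h(t)/n+1$ intervals meet $\{0,\dots,t-1\}$, and $\E\,h(t)\le tKs$. Since each $y+jsg$ is uniform and independent of $g$,
$$
t\,\E M(y,g)\le\frac2s\left(\frac{tKs}n+1\right).
$$
Letting $t\to\infty$ gives $\E M(y,g)\le2K/n$.
\end{proof}

\subsection{Cheap 0-extensions and flat boundaries}\label{sec:flat}

Let $Q=[0,\diam T]^T$, with the $\ell_\infty$ metric. We regard $T$ as a subset of $Q$ through the isometry $z\mapsto d(z,\cdot)$, and we denote the metric of $Q$ by $d$ as well. A map $X\to Q$, extended by the identity on $T$, has a cost in $I_N$ given by the same formula as for a 0-extension. The extra generality is needed only in Section \ref{sec:sparse}.

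We use some standard facts about functions of bounded variation. Give $\Omega$ its uniform probability measure. For $u:\Omega\to\R^T$ and $v\in\R^S\times\R^n$, let
$$
\Var_v(u)=\sup_\zeta\int_\Omega\langle u,\partial_v\zeta\rangle ,
$$
where $\zeta$ ranges over smooth $\R^T$-valued functions that are compactly supported in the interior of $\Omega$ and satisfy $\|\zeta(x)\|_1\le1$ for all $x$.

A uniformly bounded sequence of functions with uniformly bounded variation in each coordinate direction has a subsequence that converges almost everywhere to a function of bounded variation \cite[Theorem 3.23]{AFP00}. If $u$ has bounded variation and takes finitely many values, then its derivative is carried by its jump set, where it has density $(u^+-u^-)\otimes\nu$ with respect to surface measure \cite[\S4.4]{AFP00}. Here $u^\pm$ are the one-sided values and $\nu$ is the unit normal. In particular, there is a finite measure $\Theta$ such that
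\begin{equation}\label{eq:rankone}
\Var_v(u)=\int|\langle\nu,v\rangle|\,d\Theta\qquad\text{for every }v .
\end{equation}

\begin{lemma}\label{lem:flat}
Let $F\in\mathbb N$ and $K>0$. Suppose that, for every $N$, some map $u_N:X\to Q$ with at most $F$ values has cost at most $K$ in $I_N$. Then there is a map $\rho:Y\to Q$ with finitely many values that has rate at most $20K$ and satisfies
$$
\E\,d(\rho(y),\tau(y))\le2Kn^4 .
$$
If every $u_N$ takes values in $T$, then so does $\rho$.
\end{lemma}

\begin{proof}
Extend $u_N$ to $\Omega$ by making it constant on each cube $x+[0,\delta)^{q+n}$ with $x\in X$. The edges of the second kind show that $\Var_v(u_N)\le L(q+n)K$ for each coordinate vector $v$. Pass to a subsequence along which $u_N$ converges almost everywhere to a function $u$ of bounded variation, and along which the sets of values converge in the Hausdorff metric. After a change on a null set, $u$ has at most $F$ values. They lie in $T$ if the values of every $u_N$ do.

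The edges of the third kind give $\int_\Omega d(u(a,y),\tau(y))\le Kn^4$. In the definition of $\Var_{v_e}(u)$, approximate $\partial_{v_e}\zeta$ by a difference quotient with step $\delta$, and move the difference onto $u_N$. This gives
$$
\Var_{v_e}(u)\le\liminf_N\ \frac1{\delta|X|}\sum_{x:\ x,\,x+\delta v_e\in X}d\big(u_N(x),u_N(x+\delta v_e)\big).
$$
By the edges of the first kind, the average of $\Var_{v_e}(u)$ over $e\in E(H)$ is at most $K$.

Write $\nu=(\varphi,\xi)\in\R^S\times\R^n$ in \eqref{eq:rankone}. Then $\langle\nu,v_e\rangle=\varphi(e^+)-\varphi(e^-)+\langle\xi,b_e\rangle$, so Lemma \ref{lem:graph}(ii) yields $\int|\xi|\,d\Theta\le10K$. Define
$$
\alpha_a(\sigma)=\sigma^{-1}\,\E_{y,g}\,d\big(u(a,y+\sigma g),u(a,y)\big).
$$
The domain $\Omega$ is invariant under translations of $Y$, so difference quotients in these directions are bounded by the corresponding variation. Thus, for every $\sigma>0$,
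$$
\E_a\,\alpha_a(\sigma)\le\E_g\Var_{(0,g)}(u)=\int\E_g|\langle\xi,g\rangle|\,d\Theta\le10K .
$$
The triangle inequality gives $\alpha_a(2\sigma)\le\alpha_a(\sigma)$. By monotone convergence, $\E_a\sup_{\sigma\in2^\Z}\alpha_a(\sigma)\le10K$. Hence some $a$ satisfies
$$
\frac1{10}\sup_{\sigma\in2^\Z}\alpha_a(\sigma)+\frac1{n^4}\,\E_y\,d(u(a,y),\tau(y))\le2K ,
$$
and we take $\rho=u(a,\cdot)$.
\end{proof}

\section{The integrality gap lower bound}\label{sec:lb}

Through Lemma \ref{lem:rate}, we fix a map $\rho:Y\to T$ of rate at most $K$. Let $s$ and $Z$ be given by Lemma \ref{lem:diff}, and define $\kappa$ using this $s$. Put
$$
\lambda_z(y)=\Pr_g[\rho(y+sg)=z],\qquad D(y)=\E_g\,d(\rho(y+sg),\rho(y)).
$$
Call a label $z$ {\em heavy at $y$} if $\lambda_z(y)\ge\frac14$. Then
\begin{equation}\label{eq:heavy}
\E\,D(y)\le Ks,\qquad\text{and}\qquad d(z,\rho(y))\le4D(y)\ \text{ whenever $z$ is heavy at $y$.}
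\end{equation}

We now describe a random procedure that moves a label $z$ toward a root determined by the labels near $y$. Let $\eta=n^{-9}$ and
$$
\psi(t)=\frac{\max\big\{0,\ \min\{1,e^{2-t/n}\}-\eta\big\}}{1-\eta}.
$$
Then $\psi(t)=1$ for $t\le2n$, and $\psi(t)=0$ for $t\ge L/4$. Moreover,
\begin{equation}\label{eq:psi}
|\psi(t)-\psi(t')|\le\frac Cn\,(\psi(t)+\eta)\qquad\text{whenever }|t-t'|\le1 .
\end{equation}
When $d(z,v)<L/2$, let $z[v,i]$ be the point at distance $\min\{i,d(z,v)\}$ from $z$ on the shortest path to $v$.

\begin{definition}[Sliding toward a median]
Let $y\in Y$ and $z\in T$. A {\em trial at scale $\sigma$} draws independent standard Gaussian vectors $g_1,g_2,g_3$, sets $z_l=\rho(y+\sigma g_l)$, and {\em succeeds} with probability $\psi(\max_ld(z,z_l))$. On success, let $v$ be the median of $z_1,z_2,z_3$ in the tree of Observation \ref{obs:tree}. The trial then outputs $z[v,i]$, where $i$ is uniform in $\{1,\dots,n\}$.

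Perform $64$ independent trials at each of the scales $n,n/2,\dots,2s$, in this order, and then $n$ trials at scale $s$. Stop at the first success, and output $z$ if every trial fails. Let $\pi_{y,z}$ be the law of the output.
\end{definition}

The median $v$ depends only on $z_1,z_2,z_3$. The output is always within distance $n$ of $z$, and each probability $\pi_{y,z}(w)$ is a smooth function of $y$. By the choice of $s$, the number of trials is at most $64J+n\le1/\eta$.

Write $\sigma_j$ for the scale of the $j$th trial and $a_j=a_j(y,z)$ for its probability of success. Then $r_j=\prod_{l<j}(1-a_l)$ is the probability that the $j$th trial is reached.

Call a map $\Psi:T\to\R^n$ {\em admissible} if $|\Psi(z)-\Psi(z')|\le d(z,z')+\sqrt{n\,d(z,z')}$ for all $z,z'$. Write $\pi_{y,z}(\Psi)=\sum_w\pi_{y,z}(w)\Psi(w)$. An admissible map may change by $\sqrt n$ across a short edge. Sliding removes this factor.

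\begin{lemma}\label{lem:z}
If $\Psi$ is admissible and $z,z'$ are heavy at $y$, then $|\pi_{y,z}(\Psi)-\pi_{y,z'}(\Psi)|\le C\,d(z,z')$.
\end{lemma}

\begin{proof}
Since $|\pi_{y,z}(\Psi)-\Psi(z)|\le2n$ for every $z$, the claim holds when $d(z,z')>n$. Otherwise, the two labels are joined by a path of $d(z,z')\le n$ short edges. So it suffices to prove a constant bound when $z,z'$ are the ends of a short edge and both lie within distance $n$ of a heavy label.

Run the procedures for $z$ and $z'$ with the same Gaussian vectors and the same $i$. In each trial, use the same uniform random variable to decide success. There are three cases.

Suppose that both procedures stop at the same trial. Then they have the same median $v$, and we may assume that $z'=z[v,1]$. In that case $z'[v,i]=z[v,i+1]$, so
$$
\Big|\frac1n\sum_{i=1}^n\big(\Psi(z[v,i])-\Psi(z'[v,i])\big)\Big|=\frac1n\,\big|\Psi(z[v,1])-\Psi(z[v,n+1])\big|\le2 .
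$$

Suppose next that one procedure stops at a trial where the other continues. By \eqref{eq:psi}, this has probability at most $\frac Cn\sum_jr_j(a_j+\eta)$. That is at most $2C/n$, because $\sum_jr_ja_j\le1$ and there are at most $1/\eta$ trials. The two outputs are within distance $3n$ of each other, so their images under $\Psi$ differ by at most $5n$.

Finally, suppose that all trials fail in both procedures. A trial at scale $s$ succeeds whenever its three samples equal the nearby heavy label. This case therefore has probability at most $(63/64)^n$, and the images differ by at most $1+\sqrt n$.

Each case contributes $O(1)$ to the difference of the expectations.
\end{proof}

The next lemma controls the dependence on $y$. It is the reason for using a median: a branch of the tree that is seldom sampled contains the median much more seldom still.

\begin{lemma}\label{lem:y}
If $\Psi$ is admissible and $z$ is heavy at $y$, then
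$$
\Big|\sum_w\big\langle\nabla_y\pi_{y,z}(w),\Psi(w)\big\rangle\Big|\ \le\ C\left(1+n\,\kappa(y)+\frac{D(y)}s\right).
$$
\end{lemma}

\begin{proof}
We keep $z$ and $\Psi$ fixed, and first consider a single trial at scale $\sigma$. Let $\mathcal A$ be the event that it succeeds, let $w$ be its output, and put
$$
U(y)=\E\left[\1_{\mathcal A}\,(\Psi(w)-\Psi(z))\right].
$$
Let $\bar g=g_1+g_2+g_3$. As in \eqref{eq:gauss}, we have $\nabla\Pr[\mathcal A]=\sigma^{-1}\E[\1_{\mathcal A}\,\bar g]$ and
$$
\dv U=\sigma^{-1}\,\E\left[\1_{\mathcal A}\,\langle\bar g,\Psi(w)-\Psi(z)\rangle\right].
$$
For a unit vector $\theta$, the $L_8$ norm of $\langle\bar g,\theta\rangle$ is a universal constant. By H\"older's inequality, every event $\mathcal B$ satisfies
\begin{equation}\label{eq:levelone}
\big|\E[\1_{\mathcal B}\,\bar g]\big|\le C\Pr[\mathcal B]^{7/8}.
\end{equation}
In particular, $|\nabla\Pr[\mathcal A]|\le C/\sigma$. We claim that
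\begin{equation}\label{eq:onetrial}
|\dv U|\le Cn/\sigma .
\end{equation}

Root the tree of Observation \ref{obs:tree} at its center $z$. For $0\le h\le\log_2n$, let $w_h$ be the deepest ancestor of $w$, possibly $w$ itself, whose depth is a multiple of $n2^{-h}$. Put $w_{-1}=z$. Then $w_{\log_2n}=w$. The vertex $w_{h-1}$ is determined by $w_h$ and lies within distance $n2^{-h}$ of it, so
$$
|\Psi(w_h)-\Psi(w_{h-1})|\le2n\,2^{-h/2}.
$$
This difference is zero when $w_h=z$.

Let $t$ range over the vertices whose depth is a positive multiple of $n2^{-h}$ and at most $n$. Let $P_t=\Pr[\mathcal A\text{ and }w_h=t]$, and let $\gamma_t$ be the probability that $\rho(y+\sigma g)$ lies in the subtree rooted at $t$. If $w_h=t$, then the median lies in that subtree, and hence so do at least two of the three samples. Therefore $P_t\le3\gamma_t^2$. Subtrees rooted at the same depth are disjoint, so $\sum_t\gamma_t\le2^h$. Also $\sum_tP_t\le1$, and H\"older's inequality gives
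$$
\sum_tP_t^{7/8}\le\Big(\sum_tP_t\Big)^{3/4}\Big(\sum_t\sqrt{P_t}\Big)^{1/4}\le C\,2^{h/4}.
$$
Applying \eqref{eq:levelone} to each of the events that define the $P_t$, we obtain
$$
\big|\E\left[\1_{\mathcal A}\,\langle\bar g,\Psi(w_h)-\Psi(w_{h-1})\rangle\right]\big|\le Cn\,2^{-h/4}.
$$
Summing over $h$ proves \eqref{eq:onetrial}.

\medskip

Now consider the whole procedure. Let $U_j$ be the field $U$ for the $j$th trial. Let $A_j(y)$ be the expectation of $\Psi(\text{output})-\Psi(z)$ when the procedure is started at the $j$th trial, with $A_j=0$ after the last trial. Then $|A_j|\le2n$ and $A_j=U_j+(1-a_j)A_{j+1}$. The estimates above give
$$
|\dv A_j|\le\frac{Cn}{\sigma_j}+(1-a_j)\,|\dv A_{j+1}|.
$$
The quantity in the lemma is $|\dv A_1|$, so it is at most $Cn\sum_jr_j/\sigma_j$.

It remains to bound this sum. Since $z$ is heavy, every trial at scale $s$ succeeds with probability at least $\frac1{64}$. So, once any scale is reached, the expected number of trials performed at that scale is at most $64$. In particular, $\sum_jr_j/\sigma_j\le128/s$.

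If $d(z,\rho(y))>n$, then $n\le4D(y)$ by \eqref{eq:heavy}, and the bound $CD(y)/s$ follows.

If $d(z,\rho(y))\le n$, then at any scale that is not bad at $y$, all three samples lie within distance $2n$ of $z$ with probability at least $\frac1{64}$. The procedure passes such a scale with probability at most $(63/64)^{64}\le1/e$. Define $\sigma^*$ by $1/\sigma^*=\max\{\kappa(y),1/n\}$, so that no scale below $\sigma^*$ is bad. Then
$$
\sum_j\frac{r_j}{\sigma_j}\ \le\ \frac{128}{\sigma^*}+\sum_{l\ge1}\frac{64\cdot2^l\,e^{1-l}}{\sigma^*}\ \le\ C\left(\kappa(y)+\frac1n\right).\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:rate}
If $\E\,d(\rho(y),\tau(y))\le n^5$, then $K\ge cn$.
\end{lemma}

\begin{proof}
We may assume that $K\le n$. For $y\in Y$, define $\Psi_y:T\to\R^n$ by
$$
\Psi_y(w)_l=\frac R{2\pi}\sin\frac{2\pi(y_l-p(w)_l)}R,\qquad l=1,\dots,n .
$$
By Observation \ref{obs:holder}, $\Psi_y/C$ is admissible for every $y$. Also $|\Psi_y(w)|\le R\sqrt n$. Since $1-\cos t\le|t|$,
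\begin{equation}\label{eq:divpsi}
n\ \ge\ \dv_y\Psi_y(w)\ \ge\ \max\left\{-n,\ n-\frac{2\pi\sqrt n}R\,|y-p(w)|\right\}.
\end{equation}

Fix a smooth function $\chi:[0,1]\to[0,1]$ that equals $0$ on $[0,\frac14]$ and $1$ on $[\frac13,1]$, and put
$$
\omega_z(y)=\frac{\chi(\lambda_z(y))}{\max\{1,\sum_{z'}\chi(\lambda_{z'}(y))\}}.
$$
At most four labels are heavy at any point, and $|\nabla\lambda_z|\le1/s$ by \eqref{eq:gauss}. So $\omega_z$ is Lipschitz, with $|\nabla\omega_z|\le C/s$. Both $\omega_z$ and its gradient vanish wherever $z$ is not heavy. Outside $Z$ we have $\sum_z\omega_z=1$, and hence $\sum_z\nabla\omega_z=0$ almost everywhere outside $Z$.

Consider the Lipschitz vector field
$$
\Phi(y)=\sum_z\omega_z(y)\,\pi_{y,z}(\Psi_y)
$$
on the torus $Y$. Its divergence has mean zero. Almost everywhere, $\dv\Phi=\mathrm I+\mathrm{II}+\mathrm{III}$, where
\begin{align*}
\mathrm I&=\sum_z\omega_z\sum_w\pi_{y,z}(w)\,\dv_y\Psi_y(w),\\
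\mathrm{II}&=\sum_z\omega_z\sum_w\big\langle\nabla_y\pi_{y,z}(w),\Psi_y(w)\big\rangle,\\
\mathrm{III}&=\sum_z\big\langle\nabla\omega_z,\pi_{y,z}(\Psi_y)\big\rangle .
\end{align*}

\noindent
{\bf The first term.}
Let $z$ be heavy at $y$, and let $w$ be in the support of $\pi_{y,z}$. By \eqref{eq:heavy}, we have $d(w,\tau(y))\le n+4D(y)+d(\rho(y),\tau(y))$. Observation \ref{obs:holder} then gives
$$
|y-p(w)|\le C\big(n+D(y)+d(\rho(y),\tau(y))\big).
$$
The right side has mean at most $Cn^5$. Also, $\Pr[y\in Z]\le6Ks/J\le6n^{-6}$. Thus \eqref{eq:divpsi} yields
$$
\E\,\mathrm I\ \ge\ n-2n\Pr[y\in Z]-\frac{Cn^5\sqrt n}R\ \ge\ \frac n2 .
$$

\noindent
{\bf The second term.}
At each $y$, apply Lemma \ref{lem:y} to the admissible map $\Psi_y/C$. Lemma \ref{lem:lines} and \eqref{eq:heavy} give $\E|\mathrm{II}|\le C(1+K)$.

\medskip
\noindent
{\bf The third term.}
Outside $Z$ the gradients $\nabla\omega_z$ sum to zero. We may therefore subtract $\pi_{y,z'}(\Psi_y)$ from every $\pi_{y,z}(\Psi_y)$, for one heavy label $z'$. Lemma \ref{lem:z} and \eqref{eq:heavy} then give $|\mathrm{III}|\le CD(y)/s$. On $Z$ we use the trivial bound $|\mathrm{III}|\le CR\sqrt n/s$. By Lemma \ref{lem:diff},
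$$
\E|\mathrm{III}|\ \le\ CK+\frac{CR\sqrt n}s\cdot\frac{6Ks}J\ \le\ CK .
$$

Since $\E\dv\Phi=0$, the three estimates show that $n/2\le C(1+K)$.
\end{proof}

\begin{theorem}\label{thm:main}
For every sufficiently large $k$, there is an instance of 0-extension with $k$ terminals for which $\OPT>0$ and
$$
\OPT\ \ge\ c\,\frac{\log k}{\log\log k}\,\EMD\ \ge\ c\,\frac{\log k}{\log\log k}\,\MET .
$$
Hence both relaxations have integrality gap $\Theta(\log k/\log\log k)$.
\end{theorem}

\begin{proof}
Suppose that $K\le n/2$ and that $\OPT(I_N)\le K$ for every $N$. Lemma \ref{lem:flat} gives a map $\rho:Y\to T$ of rate at most $20K$ with $\E\,d(\rho(y),\tau(y))\le n^5$. By Lemma \ref{lem:rate}, $20K\ge cn$. So, for a smaller universal constant $c$, some $N$ satisfies $\OPT(I_N)\ge cn$. On the other hand, $\EMD(I_N)\le5$ by Lemma \ref{lem:emd}.

The instance has at most $e^{Cn\ln n}$ terminals. Given $k$, take the largest power of two $n$ for which this bound is at most $k$. Then $n=\Omega(\log k/\log\log k)$. To reach exactly $k$ terminals, add isolated terminals at distance $\diam T$ from all others. Sending the new terminals to a single old one does not increase any distance, so $\OPT$ is unchanged. The matching upper bound is the theorem of \cite{FHRT03}.
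\end{proof}

Combining Theorem \ref{thm:main} with the result of \cite{MNRS08} quoted in the introduction gives the following.

\begin{corollary}
Assume the Unique Games Conjecture. Then, for every sufficiently large fixed $k$, it is NP-hard to approximate 0-extension with $k$ terminals within a factor of $c\log k/\log\log k$.
\end{corollary}

\section{Sparsifiers and Steiner nodes}\label{sec:sparse}

In this section we apply the instances $I_N$ to graph compression. Let $G$ and $G'$ be capacitated graphs with the same terminals. We say that $G'$ is a {\em flow sparsifier of $G$ with quality $\beta$} if every multi-commodity demand on the terminals that is routable in $G$ is routable in $G'$, and every such demand that is routable in $G'$ is routable in $G$ with congestion $\beta$.

A 0-extension contracts $G$ to a graph on $T$. Some convex combination of these graphs always has quality $O(\log k/\log\log k)$ \cite{LM10,EGKRTT14}. This bound cannot be improved.

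\begin{corollary}
For every sufficiently large $k$, there is a graph with $k$ terminals for which every convex combination of 0-extensions has quality $\Omega(\log k/\log\log k)$ as a flow sparsifier.
\end{corollary}

\begin{proof}
Take the instance of Theorem \ref{thm:main}. The capacities of the convex combination form a demand $(f_{zz'})$ that is routable in it, and $\sum f_{zz'}\,d(z,z')\ge\OPT$. Every demand that is routable in $G$ with congestion $\beta$ satisfies $\sum f_{zz'}\,d(z,z')\le\beta\cdot\MET$.
\end{proof}

\subsection{Additional labels}

For $F\ge k$, let $\OPT_F$ be the infimum of the costs of maps $V\to T'$ that fix the terminals, where $T'$ ranges over metric spaces with at most $F$ points that contain $(T,d)$ isometrically. This is {\em 0-extension with Steiner nodes}. Chen and Tan \cite{CT24} proved that $\OPT_F/\MET$ can be $\Omega(\log\log k)$ when $F=O(k\log^{1-\varepsilon}k)$. Our instances give a larger gap for every $F$.

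\begin{theorem}\label{thm:steiner}
For infinitely many $k$ and for every $F\ge k$, there is an instance with $k$ terminals for which
$$
\MET\le5\qquad\text{and}\qquad\OPT_F\ge c\,\sqrt{\frac{\log k}{\log\log k}} .
$$
\end{theorem}

\begin{proof}
Let $k=|T|$, and suppose that $\OPT_F(I_N)<K$ for every $N$. For any metric space $T'\supseteq T$, the map $z\mapsto(\min\{d(z,t),\diam T\})_{t\in T}$ sends $T'$ into $Q$, is 1-Lipschitz, and fixes $T$. So Lemma \ref{lem:flat} applies and gives a map $\rho:Y\to Q$. Since $R$ is a power of two, the triangle inequality yields
$$
\E\,d\big(\tau(y+Rg),\tau(y)\big)\le20KR+4Kn^4 .
$$
Each coordinate of $Rg$ has expected distance at least $cR$ from $R\Z$. So the expected distance between $y+Rg$ and $y$ in $Y$ is at least $cR\sqrt n$. By Observation \ref{obs:holder}, the left side above is therefore at least $cR\sqrt n$. Thus $K\ge c\sqrt n$. The theorem follows from Lemma \ref{lem:emd} and the bound $k\le e^{Cn\ln n}$.
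\end{proof}

These results concern maps that give each vertex a single label. They do not determine the best quality of general flow sparsifiers, and we do not know whether the bound in Theorem \ref{thm:steiner} is sharp.

\end{document}
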